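# Szemerédi's theorem with fewer than √N random differences

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $k$ and $\delta>0$ there is $c>0$ such that $N^{1/2-c}$ random common differences suffice, with high probability, for Szemerédi's theorem on $k$-term progressions in sets of density $\delta$. This holds both in $\{1,\dots,N\}$ and in $\mathbb F_p^n$, where $N=p^n$. The bound is new for every $k\ge4$, and all previous exponents tended to $1$ as $k\to\infty$. For every $k\ge 3$ we also strengthen Altman's finite-field lower bound and its later refinements, by a power of $1/\delta$.

## 1. Introduction

Let $k\ge3$. Let $G$ be either $[N]=\{1,\dots,N\}$, or $\mathbb F_p^n$ with $p\ge k$ prime and $N=p^n$. A set $S\subset G$ is **$(k,\delta)$-intersective** if every $A\subset G$ with $|A|\ge\delta N$ contains a progression $x,x+d,\dots,x+(k-1)d$ with $d\in S\setminus\{0\}$. How large must a random set be to have this property?

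### Previous results

Frantzikinakis, Lesigne and Wierdl [14] conjectured that $\omega(\log N)$ random differences suffice in the integers. Altman [1] showed that the case $k=3$ would follow from a conjecture on the uniform approximation of dual functions by nilsequences. Briët and Green [10] later gave a counterexample to approximation of this kind.

Unconditionally, the following numbers of random differences were known to suffice.

| Number of differences | Source |
|---|---|
| $N^{1-2^{2-k}+o(1)}$ | Christ [11]; Frantzikinakis, Lesigne and Wierdl [13] |
| $N^{1-1/k+o(1)}$ | Frantzikinakis, Lesigne and Wierdl [14] |
| $N^{1-1/\lceil k/2\rceil+o(1)}$ | Briët, Dvir and Gopi [8]; Briët and Gopi [9] |
| $N^{1-2/k+o(1)}$ | Briët and Castro-Silva [7], building on [3] |
| $O(N^{1-c_0/\log\log k})$, in $[N]$ | Dahia [12] |

Here $c_0>0$ is an absolute constant, and the last two rows are the best known bounds. Dahia's proof uses arithmetic Kakeya sets. He observes that no improvement of those sets could take his argument below $N^{1/2}$.

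In the other direction, Altman [1] proved that for $k=3$ and small fixed $\delta$, one needs at least $\binom{n+1}2-11n\log_pn$ random differences in $\mathbb F_p^n$. Briët [6] extended this to $(1-o(1))n^{k-1}/(k-1)!$ for all $k$, and Zheng [17] improved the error term. The best known lower bound, due to Altman and Tung [2], is $\Omega_{p,k}(\delta^{-1}\log(1/\delta)\,n^{k-1})$ for $p>k$.

### New results

**Theorem 1.** *For every $k\ge3$ and $\delta\in(0,1)$ there is $c=c(k,\delta)>0$ such that each of the following random sets is $(k,\delta)$-intersective with probability tending to $1$ as $N\to\infty$.*

*(a) A set formed by at least $N^{1/2-c}$ independent uniform samples from $\mathbb F_p^n$. The convergence is uniform in the prime $p\ge k$ and in $n\ge1$.*

*(b) A subset of $[N]$ containing each element independently with probability $N^{-1/2-c}$.*

*Moreover, let $S\subset\mathbb N$ contain each $d$ independently with probability at least $d^{-1/2-o(1)}$. Then almost surely every set of positive upper density contains progressions of every length with common difference in $S$.*

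This improves the known upper bounds by a power of $N$ for every $k\ge4$. It follows from a uniform law of large numbers for dual functions, which is the kind of estimate that Altman deduced from his nilsequence conjecture.

For $G=\mathbb F_p^n$, let $\mathcal F$ be the set of tuples $f=(f_0,\dots,f_{k-1})$ of functions $G\to[-1,1]$. For $f\in\mathcal F$ and $D=(d_1,\dots,d_m)\in G^m$, put
$$F_f(d)=\mathbb E_{x\in G}\prod_{t=0}^{k-1}f_t(x+td),\qquad 
\Delta(D)=\max_{f\in\mathcal F}\Big|\frac1m\sum_{i=1}^mF_f(d_i)-\mathbb E_{d\in G}F_f(d)\Big|.$$

**Theorem 2.** *For every $k\ge3$ and $\varepsilon\in(0,1)$ there are $c>0$ and $N_0$ such that the following holds. Let $p\ge k$, $N=p^n\ge N_0$ and $m\ge N^{1/2-c}$. If $D$ is uniform in $G^m$, then*
$$\mathbb E\,\Delta(D)\le\varepsilon\qquad\text{and}\qquad\mathbb P(\Delta(D)>2\varepsilon)\le e^{-\varepsilon^2m/2}.$$

Our last result improves the lower bounds of [1, 2, 6, 17] for all small $\delta$, including in the case $k=3$. For an odd prime $p$, let
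$$\gamma_p=\frac{\log p}{\log(2p/(p+1))}.$$
Then $\gamma_p>\max(2.7,\log_2p)$.

**Theorem 3.** *Fix a prime $p\ge k\ge3$ and $0<\gamma<\gamma_p$. For every sufficiently small fixed $\delta>0$, a set formed by at most $\delta^{-\gamma}n^{k-1}$ independent uniform samples from $\mathbb F_p^n$ fails to be $(k,\delta)$-intersective with probability tending to $1$ as $n\to\infty$.*

The conjecture of [14] remains open. Our constant $c$ is very small, and for $k=3$ the upper bound $N^{1/3+o(1)}$ of [3, 7] is stronger than ours. Theorem 3 is a short amplification of the known lower bound and improves only its dependence on $\delta$.

### Outline of the proof of Theorem 2

As in [7, 9], we symmetrize. It then suffices to show that no $F_f$ correlates with random signs placed on $d_1,\dots,d_m$. We use a compression argument in the spirit of Katz and Trevisan [15]: we describe a nearly optimal $f$ with $o(m)$ bits. There are three steps.

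1. We choose $f$ to be *self-correcting*. Each value $f_t(x)$ is exactly the mean of a majority vote over boundedly many progressions through $x$, with differences drawn from $D$.
2. By choosing these progressions carefully, we reduce the task of describing $f$ at scale $qy$ to boundedly many such tasks at scale $y$. The number of tasks does not depend on $q$. Iteration takes us cheaply to scale $N/m$, which already gives the exponent $1/2+o(1)$.
3. Below scale $N/m$, the configurations of differences that we need are rare in $D$. Dilation invariance shows that they are nevertheless representative of $D$. This lets the iteration continue and gives the power saving.

We use the standard inequalities of Hoeffding and McDiarmid, and the following standard bound (see [5]). If $V\subset[-1,1]^m$ is finite and $\sigma$ is uniform in $\{\pm1\}^m$, then
$$\mathbb E\max_{a\in V}\frac1m\sum_i\sigma_ia_i\le\sqrt{\frac{2\log|V|}{m}}.\tag{1}$$

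In Sections 2–6 we fix $k$ and $\varepsilon$, and identify $G=\mathbb F_p^n$ with the additive group of the field $\mathbb F_N$. The indices $s,t$ range over $\{0,\dots,k-1\}$. We write $aX=\{ax:x\in X\}$. No implied constant in these sections depends on $p$ or $n$.

## 2. A self-correcting near-optimizer

Let $D\in G^m$ and $\sigma\in\{\pm1\}^m$ be independent and uniform. Put
$$\Lambda(f)=\frac1m\sum_{i=1}^m\sigma_iF_f(d_i).$$
The usual symmetrization gives
$$\mathbb E\,\Delta(D)\le2\,\mathbb E\max_{f\in\mathcal F}\Lambda(f).\tag{2}$$
Indeed, by Jensen's inequality we may replace the true mean by the mean over an independent copy $D'$. We then swap $d_i$ and $d_i'$ whenever $\sigma_i=-1$, and apply the triangle inequality. No absolute value is needed in (2), because $f_0$ can be negated.

Let $r$ be the least odd integer with $r\ge200k^2/\varepsilon^2$. For $a\in[-1,1]$, let $P(a)$ be the expected majority of $r$ independent $\pm1$ variables of mean $a$. Then $P$ is an odd, continuous, strictly increasing bijection of $[-1,1]$. Coupling the variables gives
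$$|P(a)-P(a')|\le r|a-a'|.\tag{3}$$

For a vector $v\in\mathbb R^m$, write $\overline v=\frac1m\sum_iv_i$. Given $D,\sigma,f$, define $v_t(x)\in[-1,1]^m$ by
$$v_t(x)_i=\sigma_i\prod_{s\ne t}f_s\big(x+(s-t)d_i\big).$$

**Lemma 4.** *For every $D$ and $\sigma$ there is $f\in\mathcal F$ such that*
$$\Lambda(f)\ge\max_{\mathcal F}\Lambda-\varepsilon/4\tag{4}$$
*and*
$$f_t(x)=P\big(\overline{v_t(x)}\big)\quad\text{for all }t\text{ and }x.\tag{5}$$

*Proof.* Let $\psi(y)=\int_0^yP^{-1}(a)\,da$ for $y\in[-1,1]$. This function is even and strictly convex. Hoeffding's inequality gives $1-P(a)\le2e^{-ra^2/2}$ for $a\ge0$, so
$$0\le\psi(y)\le\psi(1)=\int_0^1(1-P(a))\,da\le\sqrt{2\pi/r}\le\frac{\varepsilon}{4k}.$$
Choose $f$ maximizing $\Lambda(f)-\sum_t\mathbb E_x\psi(f_t(x))$ on the compact set $\mathcal F$. Then (4) holds.

For each $t$ we have $\Lambda(f)=\mathbb E_xf_t(x)\overline{v_t(x)}$, and $v_t$ does not involve $f_t$. For $a\in[-1,1]$, the unique maximizer of $y\mapsto ay-\psi(y)$ is $P(a)$. This proves (5). ∎

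We make the choice of $f$ invariant under dilations. Choose $f^0$ by Lemma 4 as a function of a uniform pair $(D^0,\sigma)$. Take an independent uniform $\lambda_0\in\mathbb F_N^\times$, and set
$$D=\lambda_0D^0,\qquad f_t(x)=f_t^0(x/\lambda_0).$$
From now on, $\mathbf X=(D,\sigma,f)$ denotes this random triple. The pair $(D,\sigma)$ is still uniform, and (4) and (5) still hold. For each $\lambda\ne0$, the triple $(\lambda D,\sigma,f(\cdot/\lambda))$ has the same law as $\mathbf X$.

Call a random vector $v\in[-1,1]^m$ **invariant** if $(\lambda D,v)$ and $(D,v)$ have the same law for every $\lambda\ne0$. If $z\in G$ is uniform and independent of $\mathbf X$, then
$$v_t(z)\text{ is invariant.}\tag{6}$$
This is because replacing $(D,\sigma,f,z)$ by $(\lambda D,\sigma,f(\cdot/\lambda),\lambda z)$ preserves the joint law and leaves $v_t(z)$ unchanged.

## 3. Rare configurations are representative

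Let $B,\Phi\subset G$ be nonempty, non-random sets such that the translates $\phi+B$, for $\phi\in\Phi$, are pairwise disjoint. A **copy** of $(\Phi,B)$ in $D$ is a tuple $(u,(i_\phi)_{\phi\in\Phi})\in G\times[m]^\Phi$ such that
$$d_{i_\phi}\in u+\phi+B\quad\text{for every }\phi\in\Phi.$$
For $v\in[-1,1]^m$, let $\operatorname{av}_\phi(v)$ be the average of $v_{i_\phi}$ over all copies. If there are no copies, set $\operatorname{av}_\phi(v)=0$.

**Lemma 5.** *Suppose that $|\Phi|\le K$ and that $\beta=|B|/N$ satisfies $m\beta\ge m^{-1/(8K)}$. Then for every invariant random vector $v$ and every $\phi\in\Phi$,*
$$\mathbb E\,|\operatorname{av}_\phi(v)-\overline v|\le C_Km^{-1/8},$$
*where $C_K$ depends only on $K$.*

*Proof.* We may assume that $m$ is large in terms of $K$. Put $L=|\Phi|-1$ and
$$Z(v)=\frac1{N(m\beta)^{L+1}}\sum_{\text{copies}}v_{i_\phi}.$$
Let $\mathbf 1$ be the all-ones vector. Since $Z(v)=Z(\mathbf 1)\operatorname{av}_\phi(v)$ and $|\operatorname{av}_\phi(v)|\le1$, we have
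$$|\operatorname{av}_\phi(v)-\overline v|\le|Z(\mathbf 1)-1|+|Z(v)-\overline v|.$$
The vector $\mathbf 1$ is invariant. It therefore suffices to prove that $\mathbb E|Z(v)-\overline v|=O_K(m^{-1/8})$ for every invariant $v$.

A copy with $i_\phi=i$ has $u=d_i-\phi-w$ for a unique $w\in B$. Its remaining conditions are
$$d_{i_{\phi'}}-d_i\in(\phi'+B)-(\phi+w)\qquad(\phi'\ne\phi).$$
For fixed $w$, call the sets on the right $E_1,\dots,E_L$. They are pairwise disjoint, have density $\beta$, and do not contain $0$. For $\lambda\ne0$, define
$$W_i(\lambda)=\prod_{l=1}^L\frac{\#\{j\in[m]:\lambda(d_j-d_i)\in E_l\}}{m\beta},\qquad U_i(\lambda)=W_i(\lambda)-1.$$
Then $Z(v)-\overline v$ is the average over $w\in B$ of $\frac1m\sum_iv_iU_i(1)$. So it suffices to show, for each fixed $w$, that
$$Q:=\mathbb E\Big|\frac1m\sum_iv_iU_i(1)\Big|^2=O_K(m^{-1/4}).$$

*Removing $v$.* Let $\lambda,\lambda_1,\lambda_2$ be uniform in $\mathbb F_N^\times$, independent of each other and of $(D,v)$. By invariance, we may replace $U_i(1)$ by $U_i(\lambda)$ in $Q$. Expand the square, use $|v_i|\le1$, and apply Cauchy–Schwarz to the terms with $i\ne j$. This gives
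$$Q\le\frac1{m^2}\sum_{i,j}\mathbb E_D\big|\mathbb E_\lambda U_i(\lambda)U_j(\lambda)\big|
\le\frac{\mathbb E\,U_1(1)^2}m+\Big(\mathbb E\prod_{i,a\in\{1,2\}}U_i(\lambda_a)\Big)^{1/2}.\tag{7}$$

*Computing moments.* We claim that for every $J\subset\{1,2\}^2$,
$$\mathbb E\prod_{(i,a)\in J}W_i(\lambda_a)=1+O_K(m^{-1/2}).\tag{8}$$
Call the elements $(i,a,l)$ of $J\times[L]$ *slots*. There are $e=|J|L\le4K$ of them. The left side of (8) is $(m\beta)^{-e}$ times a sum over all assignments of an index $j\in[m]$ to each slot. The summand is the probability that $\lambda_a(d_j-d_i)\in E_l$ holds for every slot and its assigned index.

There are $m^e(1+O_K(1/m))$ injective assignments that avoid $\{1,2\}$. Each has probability exactly $\beta^e$. Together they contribute $1+O_K(1/m)$.

Any other assignment uses $e'<e$ distinct indices outside $\{1,2\}$. We show that its probability is at most $2\beta^{e'+1}$. Given $d_1,d_2,\lambda_1,\lambda_2$, these $e'$ indices meet their conditions independently, each with probability at most $\beta$. The extra factor comes from one of the following cases.

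- A slot $(i,a,l)$ receives an index $j\in\{1,2\}$. If $j=i$, its condition is impossible, because $0\notin E_l$. Otherwise it is an event of probability $\beta$ determined by $d_1,d_2,\lambda_a$.
- Two slots with the same $(i,a)$ receive the same $j\ge3$. Their conditions are incompatible, because the $E_l$ are disjoint.
- Two slots with different $i$ receive the same $j\ge3$. The differences $d_j-d_1$ and $d_j-d_2$ are independent and uniform, so the two conditions have joint probability $\beta^2$.
- Two slots with the same $i$ and different $a$ receive the same $j\ge3$. Their conditions force $d_j\ne d_i$. In that case $\lambda_1(d_j-d_i)$ and $\lambda_2(d_j-d_i)$ are independent and uniform in $G\setminus\{0\}$. The joint probability is $\beta^2N/(N-1)\le2\beta^2$.

In the last two cases, the other $e'-1$ indices contribute a further factor of at most $\beta^{e'-1}$. This proves the bound $2\beta^{e'+1}$.

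For each $e'$ there are $O_K(m^{e'})$ such assignments. Their contribution is
$$O_K\big(m^{-1}(m\beta)^{-(e-e'-1)}\big)=O_K(m^{-1/2}),$$
since $0\le e-e'-1\le4K$ and $m\beta\ge m^{-1/(8K)}$. This proves (8).

Now expand $\prod_{i,a}(W_i(\lambda_a)-1)$ and apply (8). The main terms cancel, so the last term of (7) is $O_K(m^{-1/4})$.

Finally, expand $W_1(1)^2$ in the same way, with $2L$ slots, using only the probability bound $\beta^{e'}$. This gives
$$\mathbb E\,W_1(1)^2=O_K\big(1+(m\beta)^{-2K}\big)=O_K(m^{1/4}).$$
The first term on the right of (7) is therefore $O_K(m^{-3/4})$. ∎

## 4. Windows

We need sets of every size that behave like intervals. Put $B(N)=G$. For real $1\le y<N$, choose the integer $l$ with $p^l\le y<p^{l+1}$, let $h=\lfloor y/p^l\rfloor$, and put
$$B(y)=\mathbb F_p^{\,l}\times\{0,\dots,h-1\}\times\{0\}^{n-l-1}.$$

**Lemma 6.** *Let $1\le y\le y'\le N$ and $B=B(y)$.*

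*(a) $y/2\le|B|\le y$.*

*(b) For nonzero integers $a_1,\dots,a_j$, the set $a_1B+\dots+a_jB$ is covered by $|a_1|+\dots+|a_j|$ translates of $B$.*

*(c) $B(y')$ is covered by at most $4y'/y$ translates of $B$.*

*Proof.* The case $y=N$ and part (a) are immediate. In (b), coordinate $l+1$ lies in the image of an interval of $(h-1)\sum|a_i|+1\le h\sum|a_i|$ integers, and all later coordinates vanish.

For (c), suppose first that $B(y')$ has the same parameter $l$, and has $h'\ge h$ in place of $h$. Then $\lceil h'/h\rceil\le2h'/h$ translates suffice. Otherwise $B(y')$ is a union of cosets of $\mathbb F_p^{l+1}\times\{0\}^{n-l-1}$, and each coset needs at most $\lceil p/h\rceil\le2p/h$ translates. In both cases we use at most $2|B(y')|/|B|\le4y'/y$ translates. ∎

## 5. Sketches

Let $\Omega\subset G$ be nonempty and non-random. A **$(b,\eta)$-sketch for $(t,\Omega)$** is a randomized procedure that, given $\mathbf X$ and a shift $z\in G$, does the following.

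1. It draws a *public variable* $\omega$ from a finitely supported distribution determined by $D$ alone.
2. It draws a *message*, a bit string of fixed length at most $b$. The distribution of the message may depend on $\mathbf X$, $z$ and $\omega$.
3. It outputs a function $h:\Omega\to\{\pm1\}$ determined by $D$, $\omega$ and the message.

Let $g(z,x)$ be the mean of $h(x)$ for given $\mathbf X$ and $z$. We require that
$$\mathbb E_{\mathbf X}\ \max_{x\in\Omega}\ \mathbb E_{z\in G}\,|g(z,x)-f_t(z+x)|\le\eta.\tag{9}$$
We say that **$\Omega$ has $(b,\eta)$-sketches** if there is one for every $t$. Only the mean of the output has to be accurate. Any information about $\sigma$ that the output uses must be part of the message.

We will use two simple facts.

**(S1)** *Every $\Omega$ has $(|\Omega|,0)$-sketches.* For each $x\in\Omega$, send a random sign of mean $f_t(z+x)$.

**(S2)** *If $\Omega$ has $(b,\eta)$-sketches and $\Omega'$ is covered by $L$ translates $\tau+\Omega$, then $\Omega'$ has $(Lb,\eta)$-sketches.* Run the sketch at each shift $z+\tau$. For each $x\in\Omega'$, fix a $\tau$ with $x-\tau\in\Omega$, and evaluate the corresponding output at $x-\tau$. Since $z+\tau$ is uniform when $z$ is, the maximum in (9) does not increase for any value of $\mathbf X$.

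For an integer $q\ge2$, define a **$(q,y)$-set** to be a set of the form
$$X_1+\dots+X_{k-2}+B(y),\qquad 1\le|X_j|\le4q.$$
Put $\Gamma=3k^2r$. The next lemma is the main step, and its strength is that $\Gamma$ does not depend on $q$.

**Lemma 7.** *Let $K=(4q)^{k-1}$. Suppose that $1\le y\le N/q$ and*
$$\frac{my}{2N}\ge m^{-1/(8K)}.\tag{10}$$
*If every $(q,y)$-set has $(b,\eta)$-sketches, then every $(q,qy)$-set has*
$$\big(\Gamma b+rK,\ \ \Gamma\eta+rKC_Km^{-1/8}\big)\text{-sketches}.$$

*Proof.* Fix $t$ and a $(q,qy)$-set $\Omega$, and write $B=B(y)$.

*Choosing the directions.* By Lemma 6(c), $B(qy)$ is covered by $4q$ translates of $B$. Hence
$$\Omega\subset\sum_{s\ne t}X_s+B$$
for some $k-1$ sets $X_s$, each of size at most $4q$. For each $x\in\Omega$, fix elements $x_s\in X_s$ with $x\in\sum_{s\ne t}x_s+B$, and put
$$\theta(x)=-\sum_{s\ne t}\frac{x_s}{s-t}.$$
Division is allowed because $p\ge k$. This direction is chosen so that, for each $s\ne t$, the summand $x_s$ cancels at position $s$ of the progression:
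$$x+(s-t)\theta(x)\in\sum_{s'\ne s,t}\frac{s'-s}{s'-t}\,X_{s'}+B.\tag{11}$$

The function $\theta$ takes at most $K$ values. As in Ruzsa's covering lemma, let $\Phi$ be a maximal set of these values for which the translates $\phi+B$ are pairwise disjoint. By maximality, for each $x\in\Omega$ we can fix $\phi(x)\in\Phi$ with $\phi(x)\in\theta(x)+B-B$. For $s\ne t$, define
$$\Omega_s=\{x+(s-t)(\phi(x)+w):x\in\Omega,\ w\in B\}.$$
This set lies in the sum of the right side of (11) and $(s-t)(B-B+B)$. By Lemma 6(b), it is covered by $1+3|s-t|\le3k$ translates of a $(q,y)$-set.

By (S2), there is therefore a $(3kb,\eta)$-sketch for $(s,\Omega_s)$. Let $g_s$ be its mean, and put
$$e_s(\mathbf X)=\max_{x'\in\Omega_s}\mathbb E_z|g_s(z,x')-f_s(z+x')|,$$
so that $\mathbb E\,e_s\le\eta$. All sets chosen so far are non-random.

*One round of voting.* Publicly choose a uniformly random copy $(u,(i_\phi))$ of $(\Phi,B)$ in $D$. Include the at most $K$ signs $\sigma_{i_\phi}$ in the message. For each $s\ne t$, independently run the sketch for $(s,\Omega_s)$ at the shift $z+(s-t)u$. Keep its public variable public, append its message to ours, and call its output $h_s$.

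For $x\in\Omega$, let $i=i_{\phi(x)}$ and $x^{(s)}=x+(s-t)(d_i-u)$. By the definition of a copy, $d_i-u\in\phi(x)+B$, so $x^{(s)}\in\Omega_s$. The *vote* at $x$ is
$$\sigma_i\prod_{s\ne t}h_s(x^{(s)}).$$
If $D$ contains no copy, send a dummy message and let the vote be a public uniform sign.

*The sketch.* Perform $r$ independent rounds, and output the majority vote at each $x$. The law of all the public variables depends only on $D$. The message has at most
$$r\big(K+(k-1)\cdot3kb\big)\le\Gamma b+rK$$
bits. If $a(z,x)$ is the mean of one vote for given $\mathbf X$ and $z$, then the mean output is $P(a(z,x))$.

*The error.* Fix $\mathbf X$ and $x$. Given the copy, the runs for different $s$ are independent, so the mean vote is
$$\sigma_i\prod_{s\ne t}g_s\big(z+(s-t)u,\ x^{(s)}\big).$$
We have
$$z+(s-t)u+x^{(s)}=z+x+(s-t)d_i.$$
Thus, if each factor $g_s$ is replaced by the value of $f_s$ that it approximates, the expression becomes $v_t(z+x)_i$. All factors lie in $[-1,1]$, so the errors from these replacements add. The copy is chosen independently of $z$. Averaging over $z$ and over the copy gives
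$$\mathbb E_z\big|a(z,x)-\operatorname{av}_{\phi(x)}(v_t(z+x))\big|\le\sum_{s\ne t}e_s(\mathbf X).$$
This also holds when there is no copy, since the left side is then zero.

By (3) and (5), it follows that
$$\max_{x\in\Omega}\mathbb E_z\big|P(a(z,x))-f_t(z+x)\big|
\le r\sum_{s\ne t}e_s(\mathbf X)+r\sum_{\phi\in\Phi}\mathbb E_z\big|\operatorname{av}_\phi(v_t(z))-\overline{v_t(z)}\big|.$$
Take the expectation over $\mathbf X$. Lemma 5 applies, by (6), (10) and Lemma 6(a). The result is at most $r(k-1)\eta+rKC_Km^{-1/8}$, as required. ∎

**Corollary 8.** *Let $q\ge2$ and $T\ge0$ be integers. Suppose that $1\le y\le N/q^T$ and that (10) holds with $K=(4q)^{k-1}$. If $B(y)$ has $(b,\eta)$-sketches with $b\ge1$, then $B(q^Ty)$ has*
$$\big(C\Gamma^Tb,\ \ \Gamma^T(\eta+Cm^{-1/8})\big)\text{-sketches},$$
*where $C$ depends only on $k$, $r$ and $q$.*

*Proof.* A $(q,y)$-set is covered by $K$ translates of $B(y)$, so it has $(Kb,\eta)$-sketches by (S2). Apply Lemma 7 at the scales $y,qy,\dots,q^{T-1}y$. Condition (10) persists as the scale grows. The stated bounds follow from $\sum_{j<T}\Gamma^j\le\Gamma^T$. Finally, $B(q^Ty)$ is itself a $(q,q^Ty)$-set, with every $X_j=\{0\}$. ∎

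## 6. Proof of Theorem 2

Define the following constants, which depend only on $k$ and $\varepsilon$:
$$q_2=\Gamma^2,\quad K_2=(4q_2)^{k-1},\quad c=\frac1{200K_2},\quad q_1=\Gamma^{1/c},\quad K_1=(4q_1)^{k-1}.$$
We will use the large ratio $q_1$ above scale $N/m$, and the smaller ratio $q_2$ below it.

It suffices to bound $\mathbb E\,\Delta$ for $m=\lceil N^{1/2-c}\rceil$. Indeed, for a longer sequence, $\Delta$ is at most the average of $\Delta$ over its subsequences of length $m$. Note that $m\ge N^{2/5}$.

**A short sketch of the whole group.** Let $T_1,T_2$ be the largest integers such that
$$q_1^{T_1}\le N^{1/2-c},\qquad q_2^{T_2}\le N^{8c}.$$
Put $y_1=N/q_1^{T_1}$ and $y_2=y_1/q_2^{T_2}$. Then
$$y_1\ge N^{1/2+c},\qquad N^{1/2-7c}\le y_2\le q_1q_2N^{1/2-7c},$$
$$\Gamma^{T_1}\le N^{c/2},\qquad\Gamma^{T_2}\le N^{4c}.$$
For large $N$, condition (10) holds for both $(q_1,y_1)$ and $(q_2,y_2)$, because
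$$\frac{my_1}{2N}\ge\frac12\ge m^{-1/(8K_1)}$$
and
$$\frac{my_2}{2N}\ge\frac12N^{-1/(25K_2)}\ge N^{-1/(20K_2)}\ge m^{-1/(8K_2)}.$$

By (S1), $B(y_2)$ has $(y_2,0)$-sketches. Apply Corollary 8 with $q_2$ to reach $B(y_1)$, and then with $q_1$ to reach $B(N)=G$. We find that $G$ has $(b,\eta)$-sketches with
$$b=O\big(N^{9c/2}N^{1/2-7c}\big)=O\big(N^{1/2-5c/2}\big)=o(m),\qquad 
\eta=O\big(N^{9c/2}N^{-1/20}\big)=o(1).\tag{12}$$

**A short message cannot predict the signs.** Choose $z\in G$ uniformly and independently of $\mathbf X$. Run the sketches for $(0,G),\dots,(k-1,G)$ independently, all at the shift $z$. Call their outputs $h_t$ and their means $g_t$, and put $h=(h_0,\dots,h_{k-1})$.

By independence of the runs, for every $d\in G$,
$$\mathbb E[F_h(d)\mid\mathbf X,z]=\mathbb E_x\prod_tg_t(z,x+td).$$
Also $F_f(d)=\mathbb E_x\prod_tf_t(z+x+td)$. These two quantities differ by at most
$$\sum_t\mathbb E_x|g_t(z,x)-f_t(z+x)|.$$
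This bound does not depend on $d$, and by (9) its expectation is at most $k\eta$. Hence
$$\mathbb E\,\Lambda(f)\le\mathbb E\,\Lambda(h)+k\eta.$$

Now condition on $D$ and on all the public variables. The vector $\sigma$ is still uniform, while $h$ ranges over a fixed set of at most $2^{kb}$ tuples. By (1),
$$\mathbb E\,\Lambda(h)\le\sqrt{2kb\log2/m}.$$
Thus $\mathbb E\,\Lambda(f)\le o(1)$ by (12). Together with (2) and (4), this gives $\mathbb E\,\Delta(D)\le\varepsilon/2+o(1)\le\varepsilon$ for large $N$.

For any $m$, changing one $d_i$ changes $\Delta(D)$ by at most $2/m$. McDiarmid's inequality now gives the tail bound. ∎

## 7. Proof of Theorem 1

We use the counting form of Szemerédi's theorem (see [16, Chapter 11]; it is used in the same way in [7]). For every $k$ and $\delta>0$ there is $\kappa\in(0,1)$ such that
$$\mathbb E_{x,d\in G}\prod_{t=0}^{k-1}1_A(x+td)\ge\kappa$$
whenever $G$ is a finite abelian group of order coprime to $(k-1)!$ and $A\subset G$ has density at least $\delta$.

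**Part (a).** Apply Theorem 2 with $\varepsilon=\kappa/3$. By monotonicity we may take $m=\lceil N^{1/2-c}\rceil$. With probability at least $1-e^{-\varepsilon^2m/2}-m/N$, we have $\Delta(D)\le2\kappa/3$ and no $d_i$ is zero. On this event, every $A$ of density at least $\delta$ satisfies
$$\frac1m\sum_iF_{(1_A,\dots,1_A)}(d_i)\ge\kappa/3>0.$$
So $A$ contains a $k$-term progression with some nonzero difference $d_i$.

**Part (b).** Let $c'$ be the constant from (a) for density $\delta/4$. Choose a prime $p$ with $2N<p<4N$, and take $m=\lceil p^{1/2-c'}\rceil$ independent uniform samples $d_i\in\mathbb F_p$. With probability $1-o(1)$, every $A\subset[N]$ with $|A|\ge\delta N$ contains a progression $a_0,\dots,a_{k-1}$ modulo $p$ with some nonzero difference $d_i$.

Since $|a_{t-1}-2a_t+a_{t+1}|<p$, this is also a progression of integers. Let $\|d_i\|$ be the least absolute value of an integer representing $d_i$. After reversing the progression if necessary, its difference is $\|d_i\|$. Hence
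$$S'=\{\|d_1\|,\dots,\|d_m\|\}\cap[N]$$
is $(k,\delta)$-intersective with probability $1-o(1)$.

The size of $S'$ is at most $m$. Conditional on its size, $S'$ is a uniform subset of $[N]$. A random set $S$ with inclusion probability $N^{-1/2-c'/2}$ is also uniform conditional on its size, and $|S|\ge m$ with probability $1-o(1)$. We can therefore couple the two sets so that $S'\subset S$ with probability $1-o(1)$. This proves (b). We take $c$ to be the smaller of the constants obtained for (a) and (b).

**The infinite statement.** Fix $k$ and $\delta$. For some $d_0$, every $d>d_0$ lies in $S$ with probability at least $d^{-1/2-c}$. The random set in (b) avoids $[d_0]$ with probability $1-o(1)$, so it can be coupled to lie inside $S\cap[N]$ with probability $1-o(1)$.

Thus, almost surely, $S\cap[N]$ is $(k,\delta)$-intersective in $[N]$ for some $N$. A set of upper density greater than $\delta$ has at least $\delta N$ elements in some interval of length $N$. It therefore contains a $k$-term progression with difference in $S$. To finish, intersect these almost sure events over all $k\ge3$ and all $\delta\in\{1/2,1/3,\dots\}$. ∎

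## 8. Proof of Theorem 3

We use the following result of Briët [6, Theorem 1.5], whose case $k=3$ is due to Altman [1].

> For every prime $p\ge k\ge3$ there are $C,\delta_0>0$ such that a set formed by at most
> $$\binom{n+k-2}{k-1}-C(\log_pn)^2n^{k-2}$$
> independent uniform samples from $\mathbb F_p^n$ fails to be $(k,\delta_0)$-intersective with probability $1-o(1)$.

We combine this with Behrend's sphere construction [4]. Put $\rho=(p+1)/(2p)$. On $\{0,\dots,(p-1)/2\}^j$, the sum of the squares of the coordinates takes at most $jp^2$ integer values. Some level set $Y$ therefore has density at least $\rho^j/(jp^2)$ in $\mathbb F_p^j$.

If $x,y,z\in Y$ satisfy $x+z=2y$ modulo $p$, then the equation holds over the integers, because all coordinates on both sides lie in $[0,p-1]$. The three points lie on a sphere, so $x=y=z$. Thus $Y$ contains no nonconstant three-term progression.

Let $j$ be the largest integer with $\delta_0\rho^j/(jp^2)\ge\delta$. As $\delta\to0$ we have $\rho^j=\delta^{1+o(1)}$, and hence $p^j=\delta^{-\gamma_p+o(1)}$. Fix $\delta$ small enough that
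$$p^j\ge4(k-1)!\,\delta^{-\gamma}.$$

Take at most $\delta^{-\gamma}n^{k-1}$ samples from $\mathbb F_p^j\times\mathbb F_p^{n-j}$. Call a sample *relevant* if its first component is zero. The number of relevant samples is binomial with mean at most $n^{k-1}/(4(k-1)!)$. With probability $1-o(1)$, it is at most $n^{k-1}/(2(k-1)!)$.

Conditional on which samples are relevant, their second components are independent and uniform. So the quoted result applies in dimension $n-j$. With probability $1-o(1)$, it gives a set $A'\subset\mathbb F_p^{n-j}$ of density at least $\delta_0$ with no nonconstant $k$-term progression whose difference is one of these components.

The set $A=Y\times A'$ has density at least $\delta$. Any $k$-term progression in $A$ is constant in its first component. If its difference is one of the samples, that sample is therefore relevant, and the choice of $A'$ forces it to be zero. Hence the sampled set is not $(k,\delta)$-intersective. ∎
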